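\documentclass[12pt,reqno]{amsart}
\usepackage[text={420pt,660pt},centering]{geometry}
\usepackage{amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=black,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\wto}{\rightharpoonup}
\let\div\relax \DeclareMathOperator{\div}{div}
\let\Re\relax \DeclareMathOperator{\Re}{Re}
\let\Im\relax \DeclareMathOperator{\Im}{Im}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\Lip}{Lip}
\numberwithin{equation}{section}

\title[The threshold for uniqueness of planar Leray solutions]
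{The sharp dissipation threshold for uniqueness of Leray solutions in two dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine how much dissipation the unforced planar Navier--Stokes equations
need for uniqueness in Leray's class. For a regularly varying symbol
$|\xi|^2/g(|\xi|)$ with $g$ nondecreasing, uniqueness holds for all
finite-energy data if and only if
$\int^\infty \rho^{-1}g(\rho)^{-2}\,d\rho=\infty$. Thus the Lions--Prodi theorem
survives a loss of half a logarithm and no higher power, and every
hypodissipative equation has non-unique Leray solutions without a force. The
datum is an explicit oscillating vortex. For the ordinary Laplacian, the same
vortex shows that the exponential of the energy in Ladyzhenskaya's stability
estimate is optimal.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The subject of this paper is the planar Navier--Stokes system with a general
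dissipation and no body force,
\begin{equation}\label{eq:NS}\tag{NS$_m$}
\left\lbrace
\begin{aligned}
\p_t u+u\cdot\nabla u+\nabla p+\cL u&=0\\
\div u&=0
\end{aligned}\right.
\qquad\text{in }\R^2\times\R_+ ,
\end{equation}
where $\cL$ is the Fourier multiplier with symbol $m(|\xi|)$. Throughout,
$m\colon[0,\infty)\to[0,\infty)$ is continuous and nondecreasing, $m(0)=0<m(1)$,
and the following two conditions hold.
\begin{itemize}
\item[(M1)] For some $\beta\in(0,2]$ and every $\rho>0$, one has
$m(\lambda\rho)/m(\lambda)\to\rho^\beta$ as $\lambda\to\infty$.
\item[(M2)] The function $g(\rho):=\rho^2/m(\rho)$ is nondecreasing on $[1,\infty)$.
\end{itemize}
The function $g$ measures how far $\cL$ falls short of $-\Delta$. The main
examples are $\Lambda^\beta=(-\Delta)^{\beta/2}$ and the symbols
$\rho^2/\log^a(e+\rho)$, $0\le a\le2$.

Let $L^2_\sigma$ be the space of divergence-free $L^2$ fields, and write
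$\|\cdot\|$ for the $L^2$ norm. A \emph{weak solution} with datum
$u_0\in L^2_\sigma$ is a weakly continuous map $u\colon[0,\infty)\to L^2_\sigma$
with $u(0)=u_0$ and $\cL^{1/2}u\in L^2_{\rm loc}([0,\infty);L^2)$ which satisfies
\eqref{eq:NS} when tested against divergence-free Schwartz fields. It is a
\emph{Leray--Hopf solution} if, in addition,
\begin{equation}\label{eq:energy}
\frac12\|u(t)\|^2+\int_0^t\|\cL^{1/2}u\|^2\,ds\le\frac12\|u_0\|^2
\qquad\text{for all }t>0 .
\end{equation}
Leray's method \cite{Leray} gives such a solution for every datum.

For $\cL=-\Delta$, uniqueness goes back to Lions and Prodi \cite{LP} and
Ladyzhenskaya \cite{Lady}. For $\cL=\Lambda^\beta$ with $\beta<2$, Albritton and
Colombo \cite{AC} proved that it fails once a suitable force in $L^1_tL^2_x$ is
added. This leaves two questions: whether the force is needed, and where,
between the fractional powers and the Laplacian, uniqueness is lost. We answer
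both.

\begin{theorem}[The threshold for uniqueness]\label{thm:main}
Let
\[
I(m):=\int_1^\infty\frac{d\rho}{\rho\,g(\rho)^2}.
\]
\begin{itemize}
\item[(a)] If $I(m)=\infty$, then every $u_0\in L^2_\sigma$ has exactly one weak
solution.
\item[(b)] If $I(m)<\infty$, then there are arbitrarily small
$u_0\in L^2_\sigma$ with a continuum of Leray--Hopf solutions, all satisfying
\eqref{eq:energy} with equality. One of them is radial, and it differs from each
of the others on $\R^2\times(0,T)$ for every $T>0$.
\end{itemize}
\end{theorem}

Part (a) does not assume the energy inequality. Part (b) covers $\Lambda^\beta$
for all $0<\beta<2$, so it removes the force from \cite{AC}. The datum must then
be nonzero, by \eqref{eq:energy}. For $m=\rho^2/\log^a(e+\rho)$, uniqueness holds
exactly when $a\le1/2$. The vorticity of the datum in (b) is given by
\begin{equation}\label{eq:datum}
\widehat{\omega}_0(\xi)=2\pi A\,\mathbf 1_{|\xi|\ge\rho_0}\,
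\frac{\cos(K\log|\xi|)}{g(|\xi|)} .
\end{equation}
Here $K$ and $A$ are large constants depending only on $\beta$, and
$\rho_0\ge1$ is arbitrary.

The construction also has a consequence for the classical equations. For
$\cL=-\Delta$, let $\Lip(E)$ be the supremum of $\|u(t)-v(t)\|/\|u_0-v_0\|$ over
all $t>0$ and all pairs of distinct data with $\|u_0\|^2,\|v_0\|^2\le E$. The
standard uniqueness proof gives $\Lip(E)\le e^{CE}$.

\begin{theorem}[Optimality of the classical estimate]\label{thm:lip}
There is $c>0$ such that $\Lip(E)\ge e^{cE}$ for all sufficiently large $E$.
\end{theorem}

The integral $I(m)$ is explained by dimensional analysis. An eddy of size
$1/\lambda$ and energy $e$ has Reynolds number $e^{1/2}g(\lambda)$. To carry a
perturbation from infinitely small scales to a finite scale, we place an
unstable eddy, with a fixed large Reynolds number, at every scale of a geometric
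sequence. The energy required is comparable to $I(m)$. Part (a) says that no
arrangement is cheaper. When $g\equiv1$, a finite energy $E$ pays for about $E$
scales, each of which multiplies the perturbation by a fixed factor. This is
Theorem~\ref{thm:lip}.

Two features keep the proof short. First, the dissipation turns the oscillation
in \eqref{eq:datum} into a wave packet that travels outward. For large $K$, its
Rayleigh equation homogenizes to a self-adjoint problem, whose instability is
elementary and is the same at all times. Second, every perturbation argument
uses only an error bound of the form $3\|x\|$, which follows from the energy
identity and weak compactness. In particular, no derivatives of the nonlinear
perturbation are estimated, and all $\beta\in(0,2]$ are treated together.

We do not settle the related problem of whether the \emph{zero} datum can have a
nonzero weak solution, necessarily violating \eqref{eq:energy}, for every
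$\beta<2$. Its three-dimensional counterpart is a conjecture of Cheskidov, Dai
and Palasek \cite[Conjecture 1.5]{CDP}. In our solutions, what travels upward
from infinite frequency is information and not energy.

\smallskip
\emph{Previous work}. The link between instability in similarity variables and
non-uniqueness is due to Jia and \v Sver\'ak \cite{JS} and Vishik \cite{Vishik}.
Albritton, Bru\'e and Colombo \cite{ABC} used it for the forced Navier--Stokes
equations. The idea of making an inviscid instability dominant by raising the
amplitude is taken from \cite{Vishik,ABC}. The closest results in the present
setting are \cite{AC} and \cite{MS}, both with a force. Unforced planar
self-similar solutions, with numerical evidence of non-uniqueness, are studied in
\cite{HS}. In three dimensions, convex integration reaches the Leray class for
$\beta<2/3$ \cite{CDD,DR}. For the unforced three-dimensional Navier--Stokes
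equations, non-uniqueness was recently obtained from unstable self-similar
profiles \cite{HWY,CIJP} and from a cascade \cite{HQSZ3}. For the unforced planar
Euler equations, see \cite{Choi,Coi,HQSZ1,HQSZ2}; the last of these contains an
integral dichotomy for vortex arrays. These recent works precede ours in using
data that carry an instability at infinitely many scales.

The instability that we use is a relative of the long-wave instability of
oscillating shear flows \cite{MeSi,BFY}. Part (a) is in the spirit of Yudovich's
Osgood argument \cite{Yud} and of the logarithmically supercritical regularity
theorems in \cite{Tao,BMR}.

\section{Preliminaries}\label{sec:prelim}

We use $\hat f(\xi)=\int f(x)e^{-ix\cdot\xi}\,dx$. The Leray projector is $\PP$,
the sharp Fourier cutoff to $|\xi|\le R$ is $\Pi_R$, and $\Pi_\infty$ is the
identity. The dilation $D_\lambda w=\lambda^{-1}w(\cdot/\lambda)$ is unitary on
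$L^2(\R^2)$. Set $m_\lambda(\rho)=m(\lambda\rho)/m(\lambda)$. By (M1) and
monotonicity, $m_\lambda\to\rho^\beta$ locally uniformly on $[0,\infty)$.
Potter's bounds \cite[Theorem 1.5.6]{BGT} give, for $\lambda\ge1$ and
$\rho\ge1/\lambda$,
\begin{equation}\label{eq:potter}
c\min(\rho^{\beta/2},\rho^{2\beta})\le m_\lambda(\rho)
\le C\max(\rho^{\beta/2},\rho^{2\beta}).
\end{equation}
They also give $m(\rho)\ge c_\eps\rho^{\beta-\eps}$ and
$m(\rho)\le C_\eps\rho^{\beta+\eps}$ for $\rho\ge1$ and $\eps>0$.

For a projection $P$ on a Hilbert space, define the cone
\[
\cC(P)=\{x:\|(1-P)x\|\le\|Px\|\}.
\]

\begin{lemma}[Invariant cones]\label{lem:cone}
Let $G$ be a bounded operator commuting with $P$. Suppose that
$\|Gx\|\le a\|x\|$ on $\ker P$ and $\|Gx\|\ge b\|x\|$ on $\ran P$, where
$b\ge4a+48(1+\|P\|)$. Let $P'$ be a projection with $\|P'-P\|\le1/8$. If
$x\in\cC(P)$ and $\|x'-Gx\|\le3\|x\|$, then
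\[
x'\in\cC(P'),\qquad \|P'x'\|\ge\tfrac b4\|Px\| .
\]
\end{lemma}

\begin{proof}
Put $p=1+\|P\|$. Since $\|x\|\le2\|Px\|$, we have
$\|Px'\|\ge(b-6p)\|Px\|\ge\frac b2\|Px\|$ and
$\|(1-P)x'\|\le(a+6p)\|Px\|\le\frac12\|Px'\|$. Replacing $P$ by $P'$ changes each
of the two components of $x'$ by at most $\frac3{16}\|Px'\|$.
\end{proof}

The small-scale limit of the flow generated by \eqref{eq:datum} will be the
radial field
\begin{equation}\label{eq:Omega}
\begin{gathered}
\bar U(x,t)=A\,\Omega(|x|,t)\,x^\perp,\\
\Omega(r,t)=\int_0^\infty\rho^{\beta-2}\cos(K\log\rho)\,e^{-t\rho^\beta}\,
\frac{J_1(r\rho)}{r}\,d\rho .
\end{gathered}
\end{equation}
Its vorticity is $A\varpi$, where $\varpi=2\Omega+r\p_r\Omega$ and
\[
\widehat\varpi(\xi,t)=2\pi|\xi|^{\beta-2}\cos(K\log|\xi|)\,e^{-t|\xi|^\beta}.
\]
The Fourier transforms of $\nabla\bar U$, $\nabla\varpi$ and
$x\cdot\nabla\varpi$ are continuous in $t>0$ with values in $L^1$. Hence these
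functions are continuous in $t$ with values in $C_0(\R^2)$. The flow is
discretely self-similar:
\begin{equation}\label{eq:dss}
\bar U(x,t)=\Theta_0^{\beta-1}\bar U(\Theta_0x,\Theta_0^\beta t),
\qquad\Theta_0:=e^{2\pi/K}.
\end{equation}

For an integer $\ell\ge2$, let $H\subset L^2(\R^2;\mathbb C)$ consist of the
functions $\zeta(r)e^{i\ell\theta}$. With $y=\log r$, the function $r\zeta$ lies
in $L^2(dy)$, and the stream function $\phi(r)e^{i\ell\theta}$ is given by
\begin{equation}\label{eq:BS}
\phi/r=k*(r\zeta),\qquad
k(y)=-\frac{1}{2\ell}e^{-\ell|y|-y}\in L^1\cap L^2(\R).
\end{equation}
The Euler equations, linearized at the frozen flow $\Omega(\cdot,t)x^\perp$, have
the generator
\[
L(t)\zeta=B(t)\zeta+C(t)\zeta
:=-i\ell\,\Omega\,\zeta+i\ell\,\frac{\p_r\varpi}{r}\,\phi .
\]
The operator $B(t)$ is bounded and skew-adjoint on $H$. The operator $C(t)$ is
compact: by \eqref{eq:BS}, it is an $L^1$ convolution in $y$ followed by
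multiplication by $i\ell r\p_r\varpi$, which vanishes as $y\to\pm\infty$. Both are
norm continuous in $t$. In particular, the spectrum of $L(t)$ in
$\{\Re\lambda>0\}$ consists of isolated eigenvalues of finite multiplicity.

\begin{proposition}[A vortex that is unstable at all times]\label{pro:vortex}
There exist $\ell\ge2$, $K>0$ and $\gamma>0$ such that, for every $t>0$, the
operator $L(t)$ has no spectrum on the line $\Re\lambda=\gamma/t$ and has an
eigenvalue to the right of it.
\end{proposition}

\begin{proof}
\textbf{Step 1. [The profile for large $K$]}
Let
\[
M(s)=2^{s-2}\,\frac{\Gamma(s/2)}{\Gamma(2-s/2)} .
\]
For $0<\Re s<3/2$, this equals the absolutely convergent integral
$\int_0^\infty\rho^{s-2}J_1(\rho)\,d\rho$. Define
\[
a(y)=\frac{t\,\Omega(Kt^{1/\beta}e^y,t)}{|M(iK)|},\qquad
b(y)=e^{-\beta y}\exp(-e^{-\beta y}).
\]
\emph{We claim that, as $K\to\infty$ and uniformly in $t>0$,
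\begin{equation}\label{eq:profile}
a(y)-b(y)\cos(Ky-\vartheta)\to0\ \text{ locally uniformly},
\qquad a(-\infty)\to0,
\end{equation}
for suitable phases $\vartheta=\vartheta(K,t)$, and that}
\begin{equation}\label{eq:tails}
|a(y)|\le Ce^{-\beta y/4},\qquad|a(y)-a(-\infty)|\le Ce^{\beta y/4}.
\end{equation}

Insert $e^{-x}=\frac1{2\pi i}\int_{\Re\mu=3/4}\Gamma(\mu)x^{-\mu}\,d\mu$ into
\eqref{eq:Omega}. This gives
$a(y)=\Re[e^{i(\vartheta-Ky)}\Phi_K(e^{-\beta y})]$, where
\[
\Phi_K(z)=\frac1{2\pi i}\int_{\Re\mu=3/4}\Gamma(\mu)\,z^{1-\mu}\,
\frac{M(iK+\beta(1-\mu))}{M(iK)\,K^{\beta(1-\mu)}}\,d\mu .
\]
By Stirling's formula, the quotient tends to $1$ for each fixed $\mu$. Also,
$|M(s)|$ is comparable to $(1+|\Im s|)^{\Re s-2}$ on the lines
$\Re s=\pm\beta/4$, and $|M(iK)|$ is comparable to $K^{-2}$. So the quotient is
at most $C(1+|\Im\mu|)^3$ on the lines $\Re\mu=3/4$ and $\Re\mu=5/4$, while
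$\Gamma$ decays exponentially there. Dominated convergence gives
$\Phi_K(z)\to ze^{-z}$ locally uniformly, and $|\Phi_K(z)|\le Cz^{1/4}$.

Now move the contour to $\Re\mu=5/4$. It crosses a single pole, at
$\mu=1+iK/\beta$. Hence $\Phi_K(z)=c_Kz^{-iK/\beta}+O(z^{-1/4})$, with
\[
|c_K|\le C\,|\Gamma(1+iK/\beta)|/|M(iK)|\to0 .
\]
The first term contributes a constant to $a$. This proves the claim. In
particular $|a|\le C_0$ for all large $K$ and all $t$.

\medskip
\textbf{Step 2. [Rayleigh's equation]}
Write $\lambda=-i\ell c\,|M(iK)|/t$ with $\Im c>0$. In the variable $y$ of
Step~1, the equation $L(t)\zeta=\lambda\zeta$ becomes
\[
(a-c)(\phi''-\ell^2\phi)=(a''+2a')\phi .
\]
Put $q=(a-c)^2$, $\eta=\phi/(a-c)$ and $h=q(\eta'-\eta)$. We obtain
\begin{equation}\label{eq:system}
\eta'=\eta+q^{-1}h,\qquad h'=(\ell^2-1)\,q\,\eta-h .
\end{equation}
No derivative of $a$ appears here. For constant $q$, the exponents are $\pm\ell$.
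By \eqref{eq:tails} and Volterra iteration, there are solutions $Z_\pm$,
holomorphic in $c$, with
\begin{equation}\label{eq:jost}
e^{\pm\ell y}Z_\pm(y)=\big(1,(\mp\ell-1)\,q(\pm\infty)\big)
+O(e^{-\beta|y|/4})\qquad\text{as }y\to\pm\infty .
\end{equation}
The error is uniform in $K$ and $t$, and locally uniform in $c$. The Wronskian
$E_{K,t}(c)=\det(Z_-,Z_+)$ does not depend on $y$.

The number $\lambda$ is an eigenvalue if and only if $E_{K,t}(c)=0$. Indeed, an
eigenfunction satisfies $|\phi|\le Ce^y$ by \eqref{eq:BS}, and since $\ell\ge2$
this forces $(\eta,h)$ to be a multiple of both $Z_-$ and $Z_+$. Conversely, a
solution decaying at both ends has $|\phi|\le C\min(r^\ell,r^{-\ell})$, and then
$|\zeta|\le C|\phi|/r^2$ shows that $\zeta\in L^2$.

Such a solution satisfies
\[
\int q\,\big(|\eta'-\eta|^2+(\ell^2-1)|\eta|^2\big)\,dy=0 .
\]
If $|c|>2C_0$, then $\Re(q/c^2)>0$, which is incompatible with this identity. So
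all zeros of $E_{K,t}$ lie in $|c|\le2C_0$. This is Howard's argument
\cite{Howard}.

\medskip
\textbf{Step 3. [The homogenized problem]}
By \eqref{eq:profile}, on bounded intervals, $q$ and $q^{-1}$ converge weakly-$*$
to their averages over the phase, namely
\[
c^2+b^2/2\qquad\text{and}\qquad c\,(c^2-b^2)^{-3/2}.
\]
The branch is the one that gives $c^{-2}$ at $b=0$. Fundamental matrices of
linear systems converge uniformly on bounded intervals under weak-$*$ convergence
of the coefficients. Together with the uniformity in \eqref{eq:jost}, this gives
$E_{K,t}\to E_\infty$ locally uniformly on $\{\Im c>0\}$ and uniformly in $t$.
Here $E_\infty$ is the Wronskian of the averaged system.

Take $c=i\nu$ with $\nu>0$. The averaged system is then the Euler--Lagrange
equation of
\[
Q_\nu(\eta)=\int_\R\frac{(\nu^2+b^2)^{3/2}}{\nu}\,|\eta'-\eta|^2
+(\ell^2-1)\Big(\nu^2-\frac{b^2}{2}\Big)|\eta|^2\,dy .
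\]
The associated self-adjoint operator has essential spectrum
$[\ell^2\nu^2,\infty)$, and the bottom of its spectrum is continuous in $\nu$. We
have $\max b=1/e$, so $Q_1$ is coercive and $E_\infty(i)\ne0$. On the other hand,
$b^2/2>1/16$ on a nonempty open interval. A test function supported there makes
$Q_{1/4}$ negative once $\ell$ is large. Fix such an $\ell$. For some
$\nu_*\in(1/4,1)$ the bottom of the spectrum is $0$. It is then an eigenvalue, so
$E_\infty(i\nu_*)=0$.

Since $E_\infty\not\equiv0$, we can choose $\nu_0\in(1/8,1/4)$ so that $E_\infty$
has no zero with $\Im c=\nu_0$ and $|c|\le2C_0$. For large $K$ and all $t$, the
function $E_{K,t}$ then has no zero on the line $\Im c=\nu_0$. By Hurwitz's
theorem, it has a zero near $i\nu_*$. The proposition follows with
$\gamma=\ell\nu_0|M(iK)|$.
\end{proof}

From now on, $\ell$, $K$ and $\gamma$ are fixed.

\subsection{Strategy}

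For radial vorticity, the term $u\cdot\nabla u$ is a gradient. Thus
$\bar u(t)=e^{-t\cL}u_0$ solves \eqref{eq:NS} when $u_0$ has the vorticity
\eqref{eq:datum}. At a suitable sequence of lengths $1/\lambda$ and times
$1/m(\lambda)$, the rescaled flow $\bar u$ converges to $\bar U$. In
Section~\ref{sec:linear} we show that, for large $A$, the linearization at
$\bar U$ amplifies some perturbation by a large factor over each period of
\eqref{eq:dss}. In Section~\ref{sec:nonlinear} we insert a perturbation at a very
small scale and follow it outward inside an invariant cone. Its initial size is
chosen so that it reaches a prescribed size at a fixed time. Sending the starting
scale to zero gives a second solution. Section~\ref{sec:unique} is independent of
the others and proves Theorem~\ref{thm:main}(a).

\section{Linear theory}\label{sec:linear}

Consider, for $t\ge1$ and $\div V=0$,
\begin{equation}\label{eq:lin}
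\p_tV+\Lambda^\beta V+\bar U\cdot\nabla V+V\cdot\nabla\bar U+\nabla\pi=0 .
\end{equation}
Since $\div(\bar U\cdot\nabla V)=\div(V\cdot\nabla\bar U)$, the pressure is given
by $\nabla\pi=-2(1-\PP)(V\cdot\nabla\bar U)$. No harmonic part can occur, because
$V\in L^2$ and $|\bar U|\le C|x|$. Thus \eqref{eq:lin} is a transport--diffusion
equation with a Lipschitz drift and a bounded operator of order zero. By the
usual mollification and commutator argument \cite{DL}, each $y\in L^2_\sigma$
gives a unique weak solution $V(t)=S(t)y$ in
$C_{\rm w}L^2_\sigma\cap L^2_{\rm loc}\dot H^{\beta/2}$ with $V(1)=y$. It
propagates $H^1$ regularity and satisfies
\begin{equation}\label{eq:linenergy}
\|V(t)\|^2+2\int_1^t\|\Lambda^{\beta/2}V\|^2\,ds
=\|V(1)\|^2-2\int_1^t\!\!\int(V\cdot\nabla\bar U)\cdot V\,dx\,ds .
\end{equation}
Define the period map $T_0=D_{1/\Theta_0}S(\Theta_0^\beta)$. By \eqref{eq:dss},
\begin{equation}\label{eq:powers}
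T_0^k=D_{\Theta_0^{-k}}\,S(\Theta_0^{k\beta}).
\end{equation}

The next lemma serves both the linear and the nonlinear argument.

\begin{lemma}[Compactness]\label{lem:compact}
Let $1<\tau_*<\bar\tau$, $\tau_j\to\tau_*$, $\eps_j\to0$ and $R_j\to\infty$, where
$R_j=\infty$ is allowed. Let $m_j\ge0$ be symbols with $m_j\to\rho^\beta$ locally
uniformly and $m_j\ge c\rho^{\beta/2}$ for $\rho\ge1$. Let $U_j$ be
divergence-free, with $U_j(0,t)=0$ and $\nabla U_j\to\nabla\bar U$ uniformly on
$\R^2\times[1,\bar\tau]$. Suppose that $V_j\in C_{\rm w}([1,\bar\tau];L^2_\sigma)$
solves
\[
\p_tV_j+m_j(|D|)V_j+\Pi_{R_j}\PP\div\big(U_j\otimes V_j+V_j\otimes U_j
+\eps_jV_j\otimes V_j\big)=0
\]
and satisfies \eqref{eq:linenergy} with $m_j(|D|)$ and $U_j$ in place of
$\Lambda^\beta$ and $\bar U$. If $V_j(1)\wto y$ in $L^2$, then
\[
\limsup_j\|V_j(\tau_j)-S(\tau_*)y\|\le\limsup_j\|V_j(1)-y\| .
\]
\end{lemma}

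\begin{proof}
We may pass to subsequences, and so assume that $\|V_j(1)\|$ converges. The
energy identity bounds $V_j$ in $L^\infty L^2\cap L^2H^{\beta/4}$. Let $\varphi$
be a divergence-free Schwartz field with compactly supported Fourier transform.
The equation shows that $\la V_j,\varphi\ra$ is Lipschitz in time, uniformly for
large $j$. Hence a subsequence converges to some $V$ in $C_{\rm w}L^2$ and, by
Rellich's theorem, strongly in $L^2_tL^2_{\rm loc}$.

We have $|U_j-\bar U|\le o(1)|x|$, and the quadratic term contributes
$O(\eps_j)$ when tested against $\varphi$. So $V$ solves \eqref{eq:lin}. It lies
in $L^2\dot H^{\beta/2}$ by lower semicontinuity, and therefore $V=S(\cdot)y$.

The last integral in the energy identity converges, because $\nabla\bar U$
vanishes at spatial infinity. The dissipation is lower semicontinuous. Comparing
the identities for $V_j$ and $V$, we get
\[
\limsup_j\|V_j(\tau_j)\|^2-\|V(\tau_*)\|^2\le\lim_j\|V_j(1)\|^2-\|y\|^2 .
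\]
Since $V_j(\tau_j)\wto V(\tau_*)$ and $V_j(1)\wto y$, this is the assertion.
\end{proof}

\begin{proposition}[Unstable period map]\label{pro:period}
The spectrum of $T_0$ in $\{|z|>1\}$ consists of isolated eigenvalues of finite
multiplicity. Moreover, $A$ can be chosen so that the spectral radius of $T_0$
exceeds $\Theta_0^2$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:compact} to \eqref{eq:lin} itself. It shows that
$\limsup\|T_0y_j\|\le\limsup\|y_j\|$ whenever $y_j\wto0$. So the essential norm
of $T_0$ is at most $1$, which gives the first assertion.

For the second, we complexify and consider solutions whose vorticity $\zeta$ lies
in $H$. They satisfy
\begin{equation}\label{eq:vort}
\p_t\zeta=A\,L(t)\zeta-\Lambda^\beta\zeta .
\end{equation}
Let $W_A(t,s)$ be the propagator of \eqref{eq:vort} on $H$ from time $t$ to time
$t+s/A$.

\medskip
\textbf{Step 1. [Short times]}
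\emph{For each fixed $s>0$ and all sufficiently large $A$,}
\begin{equation}\label{eq:short}
\|W_A(t,s)-e^{sL(t)}\|\le3\qquad\text{\emph{for all} }t\in[1,\Theta_0^\beta].
\end{equation}

By compactness of the interval, it suffices to consider $A\to\infty$ along a
sequence on which the starting times converge to some $t$. By norm continuity, we
may freeze the coefficients at $t$, at the cost of $o(1)$ in operator norm. It
remains to study $\exp(s(B+C-A^{-1}\Lambda^\beta))$, with $B=B(t)$ and $C=C(t)$.

The contractions $N_A(s)=\exp(s(B-A^{-1}\Lambda^\beta))$ converge strongly to
$e^{sB}$, and their adjoints converge strongly to $e^{-sB}$. Expand in a Dyson
series with respect to $C$. Since $C$ is compact, every term containing a factor
$C$ converges in norm. Therefore
\[
W_A-N_A(s)\to e^{sL(t)}-e^{sB}\qquad\text{in norm}.
\]
As $\|N_A(s)-e^{sB}\|\le2$, we obtain \eqref{eq:short}.

\medskip
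\textbf{Step 2. [Growth of the vorticity]}
Let $P(t)\ne0$ be the Riesz projection of $L(t)$ onto its spectrum in
$\{\Re\lambda>\gamma/t\}$. By Proposition~\ref{pro:vortex}, it is norm continuous
in $t$. Contour integration and compactness give $\eps>0$ and $C_1$ such that, for
$t\in[1,\Theta_0^\beta]$ and $s\ge0$,
\begin{align*}
\|e^{sL(t)}x\|&\le C_1e^{s(\gamma/t-\eps)}\|x\| &&\text{on }\ker P(t),\\
\|e^{sL(t)}x\|&\ge C_1^{-1}e^{s(\gamma/t+\eps)}\|x\| &&\text{on }\ran P(t).
\end{align*}
Fix $s$ so large that $G=e^{sL(t)}$ satisfies the hypotheses of
Lemma~\ref{lem:cone} for all these $t$.

For a large integer $J$, take $A=Js/(\Theta_0^\beta-1)$. Then
$[1,\Theta_0^\beta]$ is a union of $J$ intervals of length $s/A$. On each of
them, \eqref{eq:short} holds and $P(t)$ varies by at most $1/8$. By
Lemma~\ref{lem:cone}, a solution with $\zeta(1)\in\cC(P(1))$ satisfies
\[
\zeta(\Theta_0^\beta)\in\cC(P(\Theta_0^\beta)),\qquad
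\|P(\Theta_0^\beta)\zeta(\Theta_0^\beta)\|\ge2^J\|P(1)\zeta(1)\| .
\]
By \eqref{eq:dss}, a unitary dilation conjugates $P(\Theta_0^\beta t)$ to $P(t)$,
and the same statement holds over each later period. The cone has nonempty
interior, so it contains a nonzero $\zeta(1)\in C_c^\infty(\R^2\setminus\{0\})$.
Its velocity $V(1)$ lies in $H^1$, and
\begin{equation}\label{eq:growth}
\|\zeta(\Theta_0^{k\beta})\|\ge c\,2^{Jk}\qquad\text{for all }k\ge0 .
\end{equation}

\medskip
\textbf{Step 3. [Growth of the velocity]}
By \eqref{eq:dss}, $A\|C(t)\|\le C_2/t$ for $t\ge1$. We use \eqref{eq:vort} and the
elementary bound
$(C_2/t)\rho^2-\rho^{2+\beta}\le C_3t^{-1-2/\beta}$, valid for all $\rho\ge0$.
They give
\[
\frac12\frac{d}{dt}\|\zeta\|^2
\le\frac{C_2}{t}\|\zeta\|^2-\|\Lambda^{\beta/2}\zeta\|^2
\le C_3\,t^{-1-2/\beta}\|V\|^2 .
\]
Hence $\|\zeta(t)\|^2\le\|\zeta(1)\|^2+C\sup_{1\le s\le t}\|V(s)\|^2$. Suppose
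that $r>1$ exceeds the spectral radius of $T_0$. By \eqref{eq:powers} and
\eqref{eq:linenergy}, $\|V(s)\|\le Cr^k$ for $s\le\Theta_0^{k\beta}$. Then
\eqref{eq:growth} implies $r\ge2^J$. So the spectral radius is at least $2^J$,
and it suffices to take $2^J>\Theta_0^2$.
\end{proof}

Fix this value of $A$. Choose a circle centered at $0$ that avoids the spectrum of
$T_0$, with radius strictly between $\Theta_0^2$ and the spectral radius. Let $P$
be the Riesz projection onto the spectrum outside it. It is real, nonzero and of
finite rank. For a sufficiently large integer $k$, which we now fix, set
\[
\Theta=\Theta_0^k,\qquad T=T_0^k=D_{1/\Theta}S(\Theta^\beta).
\]
Then
\begin{equation}\label{eq:Tcone}
G=T\ \text{ satisfies the hypotheses of Lemma~\ref{lem:cone} with }\ b\ge8\Theta^2 .
\end{equation}

\section{Nonlinear theory}\label{sec:nonlinear}

Let $u_0$ have the vorticity \eqref{eq:datum}, and let
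$\bar u(t)=e^{-t\cL}u_0$. Then
\begin{equation}\label{eq:size}
\|\Pi_Ru_0\|^2\le2\pi A^2\int_{\rho_0}^R\frac{d\rho}{\rho\,g(\rho)^2}.
\end{equation}
For $R<\infty$ and $R\le R'\le\infty$, the radial flow $\Pi_R\bar u$ is an exact
solution of
\begin{equation}\label{eq:trunc}
\p_tu+\cL u+\Pi_{R'}\PP\div(u\otimes u)=0,\qquad u=\Pi_{R'}u .
\end{equation}
For $R'<\infty$, this is a globally solvable ordinary differential equation in
$L^2_\sigma$. We allow $R'=\infty$ only when $\cL=-\Delta$. In both cases,
solutions depend continuously on their data and obey the energy equality.

Put $\lambda_n=\Theta^n$ and $t_n=1/m(\lambda_n)$, so that $t_n\to0$ as
$n\to\infty$. For a solution $u$ of \eqref{eq:trunc}, define
\begin{equation}\label{eq:xn}
x_n=D_{\lambda_n}\big(u-\Pi_R\bar u\big)(t_n),\qquad
a_n=g(\lambda_n)\|Px_n\| .
\end{equation}
Thus $a_n$ is the Reynolds number of the unstable part of the perturbation.

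\begin{lemma}[One step of the cascade]\label{lem:step}
There exist $n_0\ge0$, $\delta>0$ and $M_0>2$ with the following property. Let
$n>n_0$ and $R\ge\lambda_n/\delta$, and let $u$ solve \eqref{eq:trunc} for
$t\ge t_n$. If $x_n\in\cC(P)$ and $a_n\le\delta$, then
\[
x_{n-1}\in\cC(P),\qquad2a_n\le a_{n-1}\le M_0a_n .
\]
\end{lemma}

\begin{proof}
We claim that, for suitable $n_0$ and $\delta$, the hypotheses imply
\begin{equation}\label{eq:three}
\|x_{n-1}-Tx_n\|\le3\|x_n\| .
\end{equation}
The lemma follows from \eqref{eq:three}, \eqref{eq:Tcone} and
Lemma~\ref{lem:cone} with $P'=P$. Indeed,
$1\le g(\lambda_n)/g(\lambda_{n-1})\le\Theta^2$, because $g$ and $m$ are both
nondecreasing.

Suppose that the claim fails. Then there are counterexamples, indexed by $j$, with
$x_n\ne0$ and
\[
n\to\infty,\qquad R/\lambda_n\to\infty,\qquad
\eps_j:=g(\lambda_n)\|x_n\|\le2a_n\to0 .
\]
Write $\lambda=\lambda_n$, and set
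\[
U_j(\tau)=g(\lambda)\,D_\lambda\Pi_R\bar u(t_n\tau),\qquad
V_j(\tau)=\frac{D_\lambda(u-\Pi_R\bar u)(t_n\tau)}{\|x_n\|}.
\]
Since $\lambda^2t_n=g(\lambda)$, the field $V_j$ satisfies the equation and the
energy identity of Lemma~\ref{lem:compact}, with $m_j=m_\lambda$ and
$R_j=R'/\lambda$.

Because $K\log\lambda\in2\pi\mathbb Z$, the vorticity of $U_j(\tau)$ has the
Fourier transform
\[
2\pi A\,\mathbf 1_{\rho_0/\lambda\le\rho\le R/\lambda}\,
\rho^{-2}m_\lambda(\rho)\cos(K\log\rho)\,e^{-\tau m_\lambda(\rho)},
\qquad\rho=|\xi| .
\]
By \eqref{eq:potter} and dominated convergence, this tends to
$A\widehat\varpi(\cdot,\tau)$ in $L^1(\R^2)$, uniformly for
$\tau\in[1,2\Theta^\beta]$. Hence $\nabla U_j\to\nabla\bar U$ uniformly. Also
$U_j(0,\tau)=0$ by symmetry, and $\tau_j:=t_{n-1}/t_n\to\Theta^\beta$.

Pass to a subsequence along which $V_j(1)\wto y$. As $\|V_j(1)\|=1$, we have
$\limsup\|V_j(1)-y\|\le1$. We apply Lemma~\ref{lem:compact} once to $V_j$ and once
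to $S(\cdot)V_j(1)$. This gives
\[
\limsup_j\|V_j(\tau_j)-S(\Theta^\beta)V_j(1)\|\le2 .
\]
The norm on the left equals $\|x_{n-1}-Tx_n\|/\|x_n\|$, which was assumed to
exceed $3$. This contradiction proves \eqref{eq:three}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(b)]
By \eqref{eq:size}, $u_0\in L^2_\sigma$, and $\|u_0\|\to0$ as $\rho_0\to\infty$.
The radial flow $\bar u$ is a Leray--Hopf solution satisfying the energy
equality. Fix $\sigma\in(0,\delta]$ and a nonzero $e\in\ran P$.

\emph{Step 1. Choice of the seed}. Let $N>n_0$ be large, and take
$R=R'=N\lambda_N$. Then $\Pi_Ne\in\cC(P)\setminus\{0\}$. For $s\ge0$, solve
\eqref{eq:trunc} for $t\ge t_N$ with the datum determined by $x_N=s\,\Pi_Ne$. The
quantity $\max_{n_0\le n\le N}a_n$ is continuous in $s$, vanishes at $s=0$, and
tends to infinity with $s$. Choose $s$ so that it equals $\sigma$, and call the
corresponding solution $u^N$.

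Lemma~\ref{lem:step} now applies successively for $n=N,N-1,\dots,n_0+1$. In
particular, the maximum is attained at $n_0$, and
\begin{equation}\label{eq:bounds}
a_{n_0}=\sigma,\qquad
M_0^{-(n-n_0)}\sigma\le a_n\le2^{-(n-n_0)}\sigma\qquad(n_0\le n\le N).
\end{equation}
Extend $u^N$ by $\Pi_R\bar u$ on $[0,t_N)$. Its jump at time $t_N$ has norm
$\|x_N\|\le2a_N/g(1)$, which tends to $0$ as $N\to\infty$.

\emph{Step 2. The limit}. The energy equality for \eqref{eq:trunc} bounds $u^N$ in
$L^\infty L^2$ and $\cL^{1/2}u^N$ in $L^2L^2$. As in Lemma~\ref{lem:compact}, a
subsequence converges weakly in $L^2$ at every time and strongly in
$L^2_{\rm loc}$ in space-time. Since the jumps tend to zero and
$\Pi_Ru_0\to u_0$, the limit $u^\sigma$ is a weak solution with datum $u_0$, and it
satisfies \eqref{eq:energy}. In particular, $u^\sigma(t)\to u_0$ strongly as
$t\to0$.

The projection $P$ has finite rank, so \eqref{eq:bounds} passes to the limit. It
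holds for all $n\ge n_0$, with $a_n$ now computed from $u^\sigma-\bar u$. The
lower bound gives $u^\sigma(t_n)\ne\bar u(t_n)$ for all $n\ge n_0$. The identity
$a_{n_0}=\sigma$ shows that different values of $\sigma$ give different
solutions.

\emph{Step 3. Energy equality}. Let $E$ bound $\|u^N\|^2$, and set
$Z=\|\curl u^N\|^2$. The truncated nonlinearity conserves enstrophy. Hence, for
$t>t_N$ and every $\rho>0$,
\[
Z'=-2\|\cL^{1/2}\curl u^N\|^2\le-2m(\rho)(Z-\rho^2E).
\]
Taking $\rho^2=Z/(2E)$ gives $Z'\le-cZ^{1+\beta/4}$ whenever $Z\ge2E$. Thus
$u^\sigma\in L^\infty([s,\infty);H^1)$ for every $s>0$. Since
$m(\rho)\le C(1+\rho^2)$, we also have $\p_tu^\sigma\in L^\infty([s,\infty);H^{-1})$.
We may therefore test the equation with $u^\sigma$, which gives the energy
equality on $[s,t]$. Finally, let $s\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lip}]
Here $g\equiv1$. Take $\rho_0=1$, $R=\lambda_N/\delta$ and $R'=\infty$. Solve the
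Navier--Stokes equations from time $t_N$ with $x_N=se$, where
$0\ne e\in\ran P$. If $s>0$ is small enough, Lemma~\ref{lem:step} applies at
every step down to $n_0$. It gives
\[
\|(u-\Pi_R\bar u)(t_{n_0})\|\ge\|P\|^{-1}\,2^{N-n_0}\,
\|(u-\Pi_R\bar u)(t_N)\| .
\]
By \eqref{eq:size}, both solutions have squared norm at most $C_4N$ at time $t_N$.
Take $t_N$ as the initial time, and let $N=\lfloor E/C_4\rfloor$.
\end{proof}

\section{Uniqueness}\label{sec:unique}

\begin{proof}[Proof of Theorem~\ref{thm:main}(a)]
Only uniqueness needs proof. The condition $I(m)=\infty$ forces $\beta=2$, so
$m(\rho)\ge c\rho^{7/4}$ for $\rho\ge1$. Let $u$ and $v$ be weak solutions with the
same datum on a bounded time interval. Their difference $w=u-v$ solves
\[
\p_tw+\cL w+\PP(u\cdot\nabla w+w\cdot\nabla v)=0 .
\]
Write $\la\xi\ra=(1+|\xi|^2)^{1/2}$, $\kappa(\xi)=\la\xi\ra^{-1/2}$ and
$F=|\hat u|+|\hat v|$. Define
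\[
W=\int\kappa\,|\hat w|^2,\qquad D=\int\kappa\,m\,|\hat w|^2,\qquad
h=\int(1+m)\,F^2 .
\]
Then $\|F\|$ is bounded in time, and $h\in L^1_t$.

\emph{Step 1. The trilinear term}. We claim that $W$ is absolutely continuous and
\begin{equation}\label{eq:tri}
\frac12W'+D\le C\iint\kappa(\xi)\min(|\xi|,|\xi-\eta|)\,
F(\xi-\eta)\,|\hat w(\eta)|\,|\hat w(\xi)|\,d\eta\,d\xi .
\end{equation}
Test the equation with $\kappa(D)\Pi_Rw$. By incompressibility, both nonlinear
terms have kernels bounded by $C\la\xi\ra^{1/2}$. The estimate
\eqref{eq:high} below, together with a trivial bound at frequencies at most $1$,
shows that they are absolutely integrable in $(\xi,\eta,t)$. So we may let
$R\to\infty$.

For the term $w\cdot\nabla v$, the bound \eqref{eq:tri} follows from
$\hat w(\eta)\cdot(\xi-\eta)=\hat w(\eta)\cdot\xi$. For the term $u\cdot\nabla w$,
we have $\hat u(\xi-\eta)\cdot\eta=\hat u(\xi-\eta)\cdot\xi$. Antisymmetry then
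lets us replace $\kappa(\xi)$ by $\frac12(\kappa(\xi)-\kappa(\eta))$. The
resulting bound is symmetric in $\xi$ and $\eta$, so we may assume
$|\xi|\le|\eta|$. In that region,
\[
|\xi|\,|\kappa(\xi)-\kappa(\eta)|\le\kappa(\xi)\min(|\xi|,|\xi-\eta|).
\]
This proves \eqref{eq:tri}.

\emph{Step 2. Splitting at frequency $N\ge1$}. Consider first the region where one
of $|\xi|$, $|\eta|$, $|\xi-\eta|$ exceeds $N$. The two largest frequencies
$k_1,k_2$ are then comparable, and the kernel is at most
\[
\la\xi\ra^{1/2}\le CN^{-1/4}\la k_1\ra^{3/8}\la k_2\ra^{3/8}.
\]
We use $|\hat w|\le F$, Plancherel's theorem and the embedding
$H^{1/2}\subset L^4$. This region contributes at most
\begin{equation}\label{eq:high}
CN^{-1/4}\,\|F\|\,\|\la\xi\ra^{7/8}F\|^2\le CN^{-1/4}h .
\end{equation}

In the remaining region, all three frequencies are at most $N$. By (M2),
\begin{equation}\label{eq:low}
\la\xi\ra^2\le Cg(N)\,(1+m(|\xi|))\qquad\text{for }|\xi|\le N .
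\end{equation}
Let $z$ have the Fourier transform $\mathbf 1_{|\xi|\le N}|\hat w|$. Bound the
minimum in \eqref{eq:tri} by $|\xi-\eta|$, and use the embeddings
$H^{1/4}\subset L^{8/3}$ and $H^{3/4}\subset L^8$. By \eqref{eq:low}, the
contribution is at most
\begin{align*}
C\,(g(N)h)^{1/2}\,\|z\|_{L^{8/3}}\|\kappa(D)z\|_{L^8}
&\le C\,(g(N)h)^{1/2}\,\|z\|_{H^{-1/4}}\|z\|_{H^{3/4}}\\
&\le C\,g(N)\,h^{1/2}\,W^{1/2}(D+W)^{1/2}.
\end{align*}
After Young's inequality, we conclude that, at almost every time and for every
$N\ge1$,
\[
W'\le C(1+h)\big(g(N)^2W+N^{-1/4}\big).
\]

\emph{Step 3. Osgood's argument}. At times when $0<W\le1$, take $N=W^{-4}$. This
gives
\[
W'\le C(1+h)\,W\,g(W^{-4})^2 .
\]
On the other hand,
\[
\int_0^1\frac{dW}{W\,g(W^{-4})^2}=\frac14\,I(m)=\infty .
\]
Since $W(0)=0$ and $h\in L^1_t$, it follows that $W\equiv0$. Hence $u=v$.
\end{proof}

\end{document}
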